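\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
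\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}

\title[Categorical DT/PT wall-crossing for Calabi-Yau 3-folds]
{Categorical DT/PT wall-crossing and quasi-BPS categories for projective Calabi-Yau 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a categorical DT/PT correspondence for every curve class on every smooth projective Calabi-Yau 3-fold. We glue local categories of matrix factorizations into DT and PT categories, with no hypothesis on orientations. The DT category then has a semiorthogonal decomposition with the index set predicted by P\u adurariu and Toda. One summand is the PT category. The others are twisted products of quasi-BPS categories of points with PT categories, that is, sheaves of categories locally equivalent to such products. The same method gives quasi-BPS categories and a PBW decomposition for semistable sheaves.
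\end{abstract}

\maketitle

\section{Introduction}

\subsection{Categorifying the DT/PT correspondence}
Let $X$ be a smooth projective Calabi-Yau 3-fold, so that $K_X\cong\OO_X$ and $H^1(\OO_X)=0$. For $\beta\in H_2(X,\Z)$ and $n\in\Z$, let $I_X(\beta,n)$ be the Hilbert scheme of curves and let $P_X(\beta,n)$ be the moduli space of stable pairs. Their Behrend-weighted Euler characteristics satisfy
\begin{equation}\label{numerical}
\mathrm{DT}_{\beta,n}=\sum_{k\geq 0}\mathrm{DT}_{0,k}\cdot\mathrm{PT}_{\beta,n-k}.
\end{equation}
This identity was predicted in \cite{PT09} and established in \cite{Br}; see \cite{Tod10,ST} for the unweighted version.

Toda proposed that the invariants come from dg-categories glued from matrix factorizations, and that the PT category embeds in the DT category \cite[Conjecture 1.3.2]{T}. P\u adurariu and Toda refined this proposal \cite[Subsection 1.3]{PTa}. They expect that, if the categories can be defined, then
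\begin{equation}\label{expected}
\mathcal{DT}_X(\beta,n)=\Big\langle \boxtimes_{i=1}^k\mathbb{S}_X(d_i)_{v_i}\boxtimes\mathcal{PT}_X(\beta,n')\ \Big|\ -1<\frac{v_1}{d_1}<\cdots<\frac{v_k}{d_k}\leq 0\Big\rangle .
\end{equation}
Here $n'=n-\sum d_i$, and $\mathbb S_X(d)_v$ is a quasi-BPS category of $d$ points. They proved the analogous formula for the quivers which model the wall-crossing \cite{PTa}, and then for reduced classes on local surfaces \cite{PTb}.

On a local surface, the moduli spaces are open in a shifted cotangent stack, and this is how the categories are defined. A projective $X$ offers no such description. Hennion--Holstein--Robalo \cite{HHR} glue matrix factorizations up to isotopy on Deligne--Mumford stacks with suitable orientation data. As noted in \cite[\S 1.1]{BPT}, an actual gluing has been missing. In this paper we construct the categories on every projective $X$, and we prove \eqref{expected} with the products replaced by twisted products.

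\subsection{The main theorem}
Let $\mathcal T_X(\beta,n)$ be the stack of pairs $\OO_X\to F$ of class $(\beta,n)$ such that $\dim F\leq 1$ and the cokernel has finite length. It contains $I_X(\beta,n)$ and $P_X(\beta,n)$ as open substacks, and it has a projective good moduli space $T_X(\beta,n)$. It is the truncation of a $(-1)$-shifted symplectic stack $\mathfrak T_X(\beta,n)$. Over a small analytic open subset of $T_X(\beta,n)$, it is therefore the critical locus of a function $f$ on a smooth quotient stack $Y/G$.

A \emph{gluing} is a sheaf of $\Z/2$-graded dg-categories on $T_X(\beta,n)$ which is locally the category of matrix factorizations of such a function $f$. We require the local identifications to respect supports and the weights of stabilizers, see Definition \ref{def:gluing}. Restricting a gluing to the two open substacks gives sheaves of categories
\[
\mathcal{DT}_X(\beta,n)\quad\text{and}\quad\mathcal{PT}_X(\beta,n)
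\]
on $T_X(\beta,n)$. Locally they are the categories of matrix factorizations on critical charts of $I_X(\beta,n)$ and of $P_X(\beta,n)$. These are the analytic versions of the local models proposed in \cite{PTa}.

For a sequence $A=(d_i,v_i)_{i=1}^k$ in $\Z_{>0}\times\Z$, put $n'=n-\sum d_i$. Direct sum defines a finite map
\[
q_A\colon T_A:=\prod_{i=1}^k\Sym^{d_i}(X)\times T_X(\beta,n')\to T_X(\beta,n).
\]
We fix a rational number $0<\varepsilon\ll1$ and set $|A|^2=\sum_i d_i(v_i/d_i-\varepsilon)^2$.

\begin{thm}\label{thm:main}
For every $X$, $\beta$ and $n$, the stack $\mathfrak T_X(\beta,n)$ admits a gluing. For every gluing, there is a semiorthogonal decomposition
\[
\mathcal{DT}_X(\beta,n)=\Big\langle q_{A*}\cB_A\ \Big|\ -1<\frac{v_1}{d_1}<\cdots<\frac{v_k}{d_k}\leq 0\Big\rangle
\]
with the following properties.
\begin{enumerate}[(a)]
\item The summand for $k=0$ is $\mathcal{PT}_X(\beta,n)$.
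\item Each $\cB_A$ is a sheaf of categories on $T_A$ which is locally equivalent to
\[
\boxtimes_{i=1}^k\mathbb S(d_i)_{v_i}\boxtimes\mathcal{PT}(\beta,n').
\]
Its embedding is locally the categorical Hall product.
\item If $A\neq A'$ and $|A|\leq|A'|$, then $\Hom(q_{A*}\cB_A,q_{A'*}\cB_{A'})=0$.
\end{enumerate}
\end{thm}

In (b), $\mathbb S(d)_v$ is the quasi-BPS category of $\C^3$, and $\mathcal{PT}(\beta,n')$ is the category of matrix factorizations on a critical chart of $P_X(\beta,n')$. The product is spelled out in Subsection \ref{sub:final}. Taking global sections gives the following.

\begin{cor}\label{cor:main}
The PT category $\Gamma(\mathcal{PT}_X(\beta,n))$ is a semiorthogonal summand of the DT category $\Gamma(\mathcal{DT}_X(\beta,n))$. The other summands are the categories $\Gamma(T_A,\cB_A)$ with $k>0$, and
\[
K\big(\Gamma(\mathcal{DT}_X(\beta,n))\big)\cong\bigoplus_A K\big(\Gamma(T_A,\cB_A)\big).
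\]
\end{cor}

For $\beta=0$, only the terms with $n'=0$ are non-zero. In this case we obtain a categorical MacMahon formula on any projective Calabi-Yau 3-fold.

Theorem \ref{thm:main} falls short of a literal reading of \eqref{expected} in two ways. We identify $\cB_A$ with a product only locally on $T_A$, and we do not know whether a gluing can be chosen for which all these twists are trivial. Also, our construction of a gluing involves choices, and we do not prove that it is independent of them. The decomposition itself holds for all gluings.

\subsection{Quasi-BPS categories of semistable sheaves}
Fix a polarization of $X$. Let $\fM_X(\gamma)$ be the derived stack of Gieseker semistable sheaves of Chern character $\gamma$, with good moduli space $M_X(\gamma)$. We call $\gamma$ \emph{symmetric} if $\chi(E,F)=0$ whenever $E\oplus F$ is semistable of class $\gamma$. This always holds for sheaves of dimension at most one.

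\begin{thm}\label{thm:pbw}
The stack $\fM_X(\gamma)$ admits a gluing. If $\gamma$ is symmetric, then every gluing $\cC$ has a semiorthogonal decomposition
\[
\cC=\big\langle q_{A*}\cB_A\ \big|\ A=(\gamma_i,\nu_i)_{i=1}^k,\ \textstyle\sum\gamma_i=\gamma,\ \nu_1<\cdots<\nu_k\text{ in }\mathbb Q\big\rangle .
\]
Here $q_A\colon\prod_i M_X(\gamma_i)\to M_X(\gamma)$ is the direct sum map. The sheaf $\cB_A$ is locally a product of quasi-BPS categories of critical charts of the stacks $\fM_X(\gamma_i)$, in the sense of Subsection \ref{sub:weights}.
\end{thm}

We take the summands with $k=1$ as the definition of the quasi-BPS categories of $X$ in class $\gamma$.

\subsection{Ingredients of the proof}
Let $\fM$ be one of the stacks above and let $M$ be its good moduli space. Comparing Darboux charts on the overlaps of a cover leads to infinitely many coherence conditions. We avoid them by using a single family of charts.

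In Section \ref{sec:pol} we find an affine scheme $B$, \'etale over $M\times\A^r$, on which the tangent complex has a Lagrangian and for which $B\to M$ has a \emph{continuous} section. The obstruction is the index of a real Dirac operator, and we show that it vanishes. In Section \ref{sec:glue} we write the pull-back of $\fM$ to $B$ as a family of critical loci over $\A^r$. This family is locally constant, and we express this by a solution of the classical master equation. Kontsevich's formality morphism turns the solution into a flat connection on the family of categories. The gluing consists of the horizontal objects along the continuous section. In Sections \ref{sec:local} and \ref{sec:global} we describe the local summands by inequalities on weights, which every gluing respects.

Several of these ideas have precedents. Joyce--Upmeier \cite{JU} used Dirac operators to construct orientation data, and Karpov \cite{Kar} uses $KO$-theory for Calabi-Yau 4-folds. Our Darboux argument is a global form of those in \cite{BBJ,Park}. The expectation that matrix factorizations should be corrected by forms with values in polyvector fields goes back to Kapustin--Rozansky \cite{KR}, and globalizing by a flat connection is the method of Gelfand--Kazhdan and Fedosov. The decomposition of a single stalk is due to P\u adurariu--Toda \cite{PTa} for DT/PT quivers. For symmetric representations it is due to \v Spenko--Van den Bergh \cite{SVdB} and Bu--P\u adurariu--Toda \cite{BPT}. We reprove it in the form needed for gluing, and we order the summands by a norm as in \cite{BPT}.

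\section{Preliminaries}

\subsection{Notations}
We work over $\C$. A \emph{category} is an idempotent complete, pre-triangulated, $\Z/2$-graded dg- or $A_\infty$-category. Presheaves and quotients are idempotent completed without comment. Sheaves of categories are $\infty$-categorical sheaves for the analytic topology. Our spaces are finite dimensional, so equivalences can be checked on stalks.

A semiorthogonal decomposition of a sheaf is a collection of full subsheaves which gives a semiorthogonal decomposition of every stalk. The filtration of an object by its components is unique up to contractible choice. On a compact space, the global sections therefore inherit the decomposition.

Let $W$ be a virtual representation and $\lambda$ a rational cocharacter. We write $W^{\lambda>0}$ for the part of positive weight and $\det W$ for the sum of the weights. We put $\|\lambda\|_W=\sum_\alpha|\langle\lambda,\alpha\rangle|$, where $\alpha$ runs over the weights of $W$ with multiplicity.

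\subsection{Matrix factorizations}\label{sub:mf}
Let a reductive group $G$ act on a smooth affine variety $Y$, with quotient $\pi\colon Y\to Y\git G$. Let $O\subset Y\git G$ be open. Let $f$ be an invariant holomorphic function on $\pi^{-1}(O)$ which vanishes at its critical points. To an open set $O'\subset O$ we attach the category of pairs $(W,\psi)$, where $W$ is a $\Z/2$-graded representation and $\psi\colon\pi^{-1}(O')\to\End W$ is odd, equivariant and holomorphic, with $\psi^2=f$. We denote the associated sheaf on $O$ by $\MF(Y/G,f)$.

Equivariant holomorphic maps are covariants with holomorphic coefficients \cite{Rob}. Over a small semianalytic Stein compactum $L$, we are thus dealing with ordinary equivariant matrix factorizations over the regular noetherian ring $\OO(Y)\otimes_{\OO(Y)^G}\OO^{\rm an}(L)$. Pull-back, proper push-forward and localization to open subsets are available as in \cite{BFK,EP}.

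For a critical point $y$ and $E=(W,\psi)$, let $H_y(E)$ be the total cohomology of $\psi(y)$. It is a representation of the stabilizer of $y$, and it is non-zero exactly on the support of $E$. We use two standard facts.

\emph{Minimal models.} Suppose that the orbit of $y$ is closed. The analytic local rings of $Y\git G$ are henselian, so idempotents lift and contractible summands split off. On a Luna slice at $y$, every germ $E$ therefore has a model with $W=H_y(E)$. Hence $H_y$ detects isomorphisms of germs, and $H_{y'}(E)$ is a subquotient of $H_y(E)$ for $y'$ near $y$.

\emph{Kn\"orrer periodicity.} Let $G$ be a product of general linear groups, and let $(N,q)$ be an orthogonal representation of even dimension. Central extensions of $G$ by $\C^*$ split, so the spinor module $\mathsf S_N$ can be made $G$-equivariant. Tensoring with it gives an equivalence
\begin{equation}\label{knorrer}
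\MF(Y/G,f)\xrightarrow{\sim}\MF((Y\times N)/G,f+q),
\end{equation}
which multiplies $H_y$ by $\mathsf S_N$. The largest $\lambda$-weight of $\mathsf S_N$ is $\frac14\|\lambda\|_N+\langle\lambda,\varsigma\rangle$, where $2\varsigma$ is a character of $G$.

\subsection{Critical charts and gluings}\label{sub:charts}
Let $\fM$ be a $(-1)$-shifted symplectic stack whose truncation $\cM$ has a good moduli space $M$. The stack $\cM$ is d-critical \cite{BBBJ}. A \emph{critical chart} over an open set $U\subset M$ is a triple $(Y,G,f)$ as above, together with an isomorphism of analytic d-critical stacks $\Crit(f)/G\cong\cM_U$.

We identify $x\in M$ with the closed point of $\cM$ above it, and we write $G_x$ for its stabilizer and $R_x$ for its tangent space. A chart is \emph{minimal} at $x$ if $Y=R_x$, $G=G_x$, and $x$ is the origin. By Luna's theorem and the equivariant splitting lemma, every chart is, near $x$, the product of a minimal chart with an orthogonal representation $(N,q)$.

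\begin{lemma}\label{lem:minimal}
Two minimal charts at $x$ differ by an equivariant change of coordinates. For the stack of zero-dimensional sheaves on $X$, the minimal chart at $\OO_p^{\oplus d}$ is equivalent to $(\mathfrak{gl}(d)^{\oplus3},GL(d),\Tr x[y,z])$.
\end{lemma}

\begin{proof}
Let $f_0,f_1$ be invariant germs with the same Jacobian ideal $I$. Suppose that $f_1-f_0$ and its partial derivatives lie in $\mathfrak mI$. Then $f_s=f_0+s(f_1-f_0)$ has Jacobian ideal $I$ for all $s$. So $f_0-f_1=\xi_s(f_s)$ for invariant vector fields $\xi_s$ vanishing at the origin, and their flow carries $f_0$ to $f_1$.

For two minimal charts, extend the isomorphism of critical loci to an equivariant automorphism of $(R_x,0)$. We then have $f_1-f_0\in I^2$ and $I\subset\mathfrak m^2$, so the previous paragraph applies.

For $\OO_p^{\oplus d}$, local coordinates on $X$ allow us to assume that the Jacobian ideal $I$ of the minimal potential $f_1$ is the ideal of commuting triples. This ideal is generated by quadrics. Let $f_0$ be the cubic term of $f_1$. Its derivatives generate $I$, and those of $f_1-f_0$ lie in $\mathfrak mI$. Euler's formula gives $f_1-f_0\in\mathfrak mI$ and $f_0\in I$. Finally, every invariant cubic in $I$ is a multiple of $\Tr x[y,z]$.
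\end{proof}

\begin{defn}\label{def:gluing}
A \emph{gluing} on $\fM$ is a sheaf of categories $\cC$ on $M$, with a cover of $M$ by critical charts and equivalences $\cC|_U\simeq\MF(Y/G,f)|_U$. For every point $y$ of $\cM$, we require the following classes in the representation ring of its stabilizer to be independent of the chart:
\[
\Theta_y:=T_yY-\g,\qquad H_y(E)\ \text{ for each germ $E$ of $\cC$}.
\]
For an open substack $\mathcal U\subset\cM$, let $\cC_{\mathcal U}$ be the quotient of $\cC$ by the subsheaf of objects whose support does not meet $\mathcal U$.
\end{defn}

In a chart, $\cC_{\mathcal U}$ is the category of matrix factorizations on an open subset of $Y/G$ which meets the critical locus in $\mathcal U$. For $\fM=\mathfrak T_X(\beta,n)$, we set
\[
\mathcal{DT}_X(\beta,n):=\cC_{I_X(\beta,n)},\qquad \mathcal{PT}_X(\beta,n):=\cC_{P_X(\beta,n)}.
\]
These quotients play the role of the singular support quotients in \cite{PTb}.

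\subsection{The moduli stacks}\label{sub:stacks}
Sending a pair to the complex $I=(\OO_X\to F)$ embeds $\mathcal T_X(\beta,n)$ as an open substack of the stack of complexes with trivialized determinant. We recall the reason. Let $I'$ be a deformation of $I$ over an Artinian ring, and let $C$ be the support of $F$. Away from $C$, the determinant identifies $I'$ with $\OO$. The local cohomology of $\OO$ along $C$ lies in degrees $\geq2$. The sheaf $\mathcal H^2_C(\OO)$ has no sections with finite support, while $\mathcal H^1(I)$ has finite support. The identification therefore extends uniquely to a map $I'\to\OO$, whose cone is a flat deformation of $F$. Thus the map from pairs to complexes is an \'etale monomorphism.

Let $\mathfrak T_X(\beta,n)$ be the corresponding derived open substack. Both it and $\fM_X(\gamma)$ are $(-1)$-shifted symplectic, and the underlying pairing is Serre duality \cite{PTVV}. From now on, $\fM$ is one of these two stacks. For $m\gg0$, let $\cV$ be the vector bundle on $\cM$ with fibre $H^0(F(m))$. Stabilizers act faithfully on $\cV$.

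\begin{lemma}\label{lem:quotient}
We have $\fM=\fZ/G$, where $G$ is a general linear group and $\fZ$ is a derived scheme with an invariant affine morphism to a projective space $P$. This morphism identifies $M$ with a closed subscheme of $P$.
\end{lemma}

\begin{proof}
The GIT constructions in \cite[Section 3]{ST} and \cite[Chapter 4]{HL} show that $M$ is projective. They also show that an ample line bundle on $M$ pulls back to a product of powers of the bundles $\det H^0(F(l))$. (For $\beta=0$, the stack of pairs is a vector bundle over the stack of zero-dimensional sheaves.) These bundles are determinants of cohomology of the universal complex, so the pull-back extends to a line bundle $\mathcal L$ on $\fM$.

Let $\mathcal P$ be a perfect complex on $\fM$ in degrees $\leq0$. The obstructions to extending a section of $\mathcal P\otimes\mathcal L^k$ from $\cM$ to $\fM$ lie in $H^{i+1}(\cM,\mathcal P\otimes\pi_i\OO\otimes\mathcal L^k)$ for $i\geq1$. These groups vanish if $i\geq\dim M$, and the others vanish for $k\gg0$. Taking $\mathcal P=\OO$ extends a projective embedding of $M$ to a map $\fM\to P$.

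For sheaves, the bundle $\cV$ extends to $\fM$. For pairs, take $\mathcal P=R\Gamma(I(m))^\vee$. On $\cM$, the map $H^0(\OO_X(m))^\vee\otimes\OO\to\mathcal P$ has fibre $\cV^\vee$. Precompose it with a surjection from $(\mathcal L^{-k})^{\oplus N}$, and extend the composite to $\fM$. The fibre of the extension is a vector bundle whose restriction to $\cM$ surjects onto $\cV^\vee$. In both cases we have a vector bundle on $\fM$ with faithful stabilizer actions. Its frame bundle $\fZ$ is affine over $P$ by Serre's criterion.
\end{proof}

\section{Polarizations of the tangent complex}\label{sec:pol}

In this section and the next we may assume that $M$ is connected. Let $Z$ be the truncation of $\fZ$. For a morphism $B\to M$, write $Z_B=Z\times_MB$. We denote by $\T$ and $\T_{\fZ}$ the pull-backs to $Z_B$ of the tangent complexes of $\fM$ and $\fZ$.

\subsection{Self-dual complexes}
We consider bounded complexes of equivariant bundles, either on an affine scheme or on a compact space. A \emph{self-dual complex} is a complex $C$ with a homotopy equivalence $C\to C^\vee[-1]$ which has the symmetry of a $(-1)$-shifted symplectic form. An example is a symmetric map $E\to E^\vee$ placed in degrees $0$ and $1$. An \emph{isotropic} map is a map $L\to C$ with a null-homotopy of the restricted form. It is \emph{Lagrangian} if its reduction $L^\perp/L$ is zero.

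We use the following facts from algebraic surgery \cite[Sections 3 and 4]{Ran}. A reduction of $C$ has the same Witt class as $C$, and its Lagrangians lift to Lagrangians of $C$. The Witt class of $C$ is zero if and only if $C$ has a Lagrangian. In that case $C$ is the cone of a symmetric chain map, since $2$ is invertible, so it is equivalent to a complex whose duality is an isomorphism. In such a \emph{strictly} self-dual complex, the part of degree $\geq1$ is a Lagrangian. In particular, if $C$ has amplitude $[0,1]$ and its Witt class is zero, then it has a Lagrangian $N[-1]$ with $N$ a vector bundle.

A \emph{polarization} over an affine $B$ is a $G$-bundle $E$ on $Z_B$ with a map $\T_{\fZ}\to E$ and a Lagrangian structure on the map from its fibre to $\T$. The fibre then has amplitude $[1,2]$, so $E^\vee$ surjects onto the pull-back of $\Omega_Z$. The goal of this section is the following.

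\begin{thm}\label{thm:pol}
There is an affine scheme $B'$, \'etale over $P\times\A^r$ for some $r$, such that $B:=B'\times_PM$ carries a polarization and $B\to M$ has a continuous section $\sigma$.
\end{thm}

\subsection{Vanishing of the topological Witt class}
Let $K\subset G$ be a maximal compact subgroup.

\begin{prop}\label{prop:witt}
Let $J\to M$ be a morphism from an affine scheme of finite type, and let $\Sigma\subset Z_J(\C)$ be compact and $K$-invariant. The class of $\T|_\Sigma$ in the Witt group $W(\Sigma)$ of complexes of topological $K$-bundles is zero.
\end{prop}

\begin{proof}
Resolve the universal complex on $X\times Z_J$ by a bounded complex $E^\bullet$ of $G$-bundles. The endomorphisms of positive degree form an isotropic subcomplex of $R\Gamma(X,\End E^\bullet)[1]$, with reduction $\bigoplus_iR\Gamma(X,\End E^i)[1]$. Fixing the determinant removes $R\Gamma(X,\OO_X)[1]$, which is of the same form. It is thus enough to show that the Witt class $w(E)$ of $R\Gamma(X,\End E)[1]|_\Sigma$ vanishes for a single vector bundle $E$.

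\setcounter{step}{0}
\begin{step}
We define a homomorphism $\mathsf w\colon KO_K^{-6}(\Sigma)\to W(\Sigma)$ which kills the image of complex K-theory.
\end{step}

The group $KO_K^{-6}(\Sigma)$ is generated by equivariant complex Hilbert modules $H$ over $C(\Sigma)$ with a symmetric Fredholm operator $q\colon H\to H^\vee$. The relations are direct sums, invertible operators and norm-continuous homotopies. This is the description in \cite{AS,Kas}, since $q$ is the same as a real self-adjoint operator anticommuting with the complex structure. Complex K-theory maps to the classes with $H$ of finite rank.

After adding an invertible form, we may assume that $H$ is the standard Hilbert module. Then $q$ is an isomorphism between summands of finite corank. So $(H\to H^\vee)$ is homotopy equivalent to a self-dual complex of finite rank, and we let $\mathsf w(q)$ be its Witt class.

Suppose that $q$ is non-degenerate on a summand of finite corank. The orthogonal complement is then a strictly self-dual complex of finite rank, so $\mathsf w(q)=0$. This condition is open in the norm topology. It holds for every form $\left(\begin{smallmatrix}0&p\\p^\vee&0\end{smallmatrix}\right)$ with $p$ Fredholm, and in particular for $q\oplus(-q)$. Hence $\mathsf w(q')=\mathsf w(q)$ for $q'$ close to $q$. This shows that $\mathsf w$ is well defined, and it clearly vanishes on forms of finite rank.

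\begin{step}
Let $\Ad E$ be the real bundle of Hermitian endomorphisms of $E$. Let $\int_X$ be the product with the class of the Dirac operator of the spin manifold $X$. We show that $w(E)=\mathsf w(\int_X\Ad E)$.
\end{step}

Let $\mathcal H^i$ be the completion of $\Omega^{0,i}(X,\End E)$ in the Sobolev norm of order $\frac32-i$, regarded as a family over $\Sigma$. The Serre pairing identifies $\mathcal H^{3-i}$ with the dual of $\mathcal H^i$, and $w(E)$ is the class of $(\mathcal H^\bullet,\bar\partial)[1]$. By compactness, there is an equivariant map from $\mathcal H^0$ to a bundle $\Gamma$ of finite rank which is fibrewise injective on $\ker\bar\partial$. Reduction along the dual map gives
\[
\mathcal H^0\to\mathcal H^1\oplus\Gamma\to\mathcal H^2\oplus\Gamma^\vee\to\mathcal H^3 .
\]
The first arrow is split injective. It has a left inverse $h$ which differs from $(1+\bar\partial^*\bar\partial)^{-1}\bar\partial^*$ by a compact operator. Thus $w(E)=\mathsf w(q)$, where $q(a)=\langle a,\bar\partial a\rangle$ on $\ker h$.

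Now consider the form $\langle a,\bar\partial a\rangle+2\langle ha,b\rangle$ on $(\mathcal H^1\oplus\Gamma)\oplus\mathcal H^3$. It is the sum of $q$ and the invertible hyperbolic form on $\mathcal H^0\oplus\mathcal H^3$. Up to the summand $\Gamma$, a compact operator and an invertible change of the variable $b$, it is also the form defined by $\bar\partial+\bar\partial^*$ on $\Omega^{0,\rm odd}(X,\End E)$. This operator has the symbol of the real Dirac operator coupled to $\Ad E$, which proves the claim.

\begin{step}
We show that $\mathsf w(\int_X\Ad\xi)=0$ for all $\xi\in K^0_K(X\times\Sigma)$.
\end{step}

For a pointed compact $K$-space $S$, the operation $E\mapsto E\boxtimes\bar E$ on complexes of bundles gives a natural multiplicative map
\[
\mathsf N\colon\widetilde K_K(S)\to\widetilde{KR}_K(S\wedge S).
\]
Here the involution exchanges the factors, and $KR$ is Real K-theory \cite{At}. The restriction of $\mathsf N$ to the diagonal is $\Ad$, and $\mathsf N$ sends the Bott class to a periodicity class of $KR$. The class $\Ad(\xi+\xi')-\Ad\xi-\Ad\xi'$ comes from complex K-theory. So $\xi\mapsto\mathsf w(\int_X\Ad\xi)$ is additive, and it suffices to treat a set of generators.

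Decompose $K^*(X)$ into cyclic groups. Write the $j$th summand as $\widetilde K^*(S_j)$, where $S_j$ is a sphere or a Moore space. Choose a Spanier--Whitehead duality $\epsilon_j\colon S^{2l}\to S_j'\wedge S_j$, where $S'_j$ is again a sphere or a Moore space. By the Bockstein sequence, the inclusion of the $j$th summand has the form $\zeta\mapsto\epsilon_j^*(e_j\zeta)$ for some $e_j\in\widetilde K(X_+\wedge S_j')$, up to Bott periodicity. The same formula defines a map
\[
\bigoplus_j\widetilde K_K^*(S_j\wedge\Sigma_+)\to K_K^*(X\times\Sigma).
\]
This is a map of equivariant cohomology theories in $\Sigma$, and it is bijective for orbits. It is therefore always bijective, and we may assume that $\xi=\epsilon_j^*(e_j\zeta)$.

Apply $\mathsf N$, restrict to the diagonals of $X$ and $\Sigma$, and integrate over $X$. Up to periodicity, this expresses $\int_X\Ad\xi$ as the pull-back along $\epsilon_j\wedge \epsilon_j$ of the product of $\mathsf N(\zeta)$ with
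\[
\int_X\mathsf N(e_j)\in\widetilde{KR}^{-6}(S_j'\wedge S_j').
\]
This group is zero. For a sphere it equals $KO^{-6}(\mathrm{pt})=0$ by $(1,1)$-periodicity. For a Moore space with cells of dimensions $a$ and $a+1$, the space $S_j'\wedge S_j'$ is filtered with quotients $S^a\wedge S^a$, $(\Z/2)_+\wedge S^{2a+1}$ and $S^{a+1}\wedge S^{a+1}$. The outer two are of the kind just treated, and the middle one contributes $\widetilde K^{-6}(S^{2a+1})=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pol}}
Let $J_P\to P$ be a Jouanolou torsor, that is, an affine bundle with affine total space. Its restriction $J\to M$ has a continuous section. Let $\Sigma$ be the part of the Kempf--Ness set of $Z_J$ which lies over this section. It is compact. Each fibre of $\Sigma\to M$ is one orbit $Kz$, where $Gz$ is closed and $K_z$ is Zariski dense in $G_z$; see \cite{Sch}.

The reduction of $\T$ along $\g^\vee[-2]\to\T$ has amplitude $[0,1]$. Represent it on $Z_J$ by a map $u\colon E_0\to F_0$, with pairing $\theta\colon E_0\to F_0^\vee$. A Lagrangian $N[-1]$ in this complex consists of a map $\alpha\colon N\to F_0$ and a symmetric form $b$ on $N$ such that
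\begin{equation}\label{matrix}
\begin{pmatrix}u&\alpha\\ \alpha^\vee\theta&b\end{pmatrix}\colon E_0\oplus N\to F_0\oplus N^\vee
\end{equation}
is invertible. It gives a polarization with $E=N^\vee$. By Proposition \ref{prop:witt}, such data exist topologically on $\Sigma$. Write $N$ as the image of an idempotent $e$ on the trivial bundle attached to a representation $W$. Then $(e,\alpha,b)$ is a continuous $K$-invariant section of the algebraic bundle $\End W\oplus\Hom(W,F_0)\oplus\Sym^2W^\vee$.

Let $s_1,\dots,s_m$ generate the invariant algebraic sections of this bundle over $\OO(J)$. At $z\in\Sigma$ they span the $K_z$-invariant part of the fibre. Using a partition of unity on $M$, we approximate $(e,\alpha,b)$ uniformly by $\sum a_is_i$, with $a_i\colon M\to\C$ continuous. The $a_i$ define a continuous section of $J\times\A^m\to M$. Over $J\times\A^m$ there is a tautological algebraic triple $(e',\alpha',b')$.

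Along the section, the eigenvalues of $e'$ are close to $0$ or to $1$. Pass to the \'etale scheme over $J\times\A^m$ which parametrizes factorizations of the characteristic polynomial of $e'$ into two coprime monic factors. The section lifts, and the spectral projector of $e'$ defines an algebraic bundle close to $N$. For this bundle, \eqref{matrix} is invertible on the closed orbits above the section. It is therefore invertible above a Zariski neighborhood $B_1$ of the section. Thus $B_1$ is smooth over $J$ and has a continuous section over $M$. After replacing $B_1$ by a Jouanolou torsor, it is affine and carries a polarization.

Lift $B_1$ to a smooth affine scheme $B_2$ over $J_P$, using \cite[Tag 07M8]{Stacks}. Embed $B_2$ in $P\times\A^r$, and realize its normal bundle as a complement to $T_{B_2/P}$ in $\OO^{\oplus r}$. Translation maps the total space of the normal bundle to $P\times\A^r$, and this map is \'etale along the zero section. We take for $B'$ a principal open neighborhood of the zero section on which it is \'etale. \qed

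\section{Gluing categories of matrix factorizations}\label{sec:glue}

In this section we prove the existence statements of Theorems \ref{thm:main} and \ref{thm:pbw}.

\begin{thm}\label{thm:glue}
The stack $\fM$ admits a gluing.
\end{thm}

We fix $B'$, $B$ and $\sigma$ as in Theorem \ref{thm:pol}. Let $t_1,\dots,t_r$ be the coordinates on $\A^r$. Let $\Lambda$ be the exterior algebra on the $dt_i$, and put $d=\sum dt_i\,\partial_{t_i}$. The grading of $\Lambda$ is called the \emph{form degree}. Tangent bundles and critical loci are taken relative to $\A^r$, and $d_v$ is the relative de Rham differential.

\subsection{A flat family of Darboux charts}
Let $Y_0$ be a smooth $G$-variety and let $Y\subset Y_0\times\A^r$ be an invariant affine open subset. Put
\[
R_Y=\Sym_{\OO(Y)}(T_Y[1]\oplus\g[2]),\qquad R_Y[c]=R_Y\otimes\wedge^\bullet\g^\vee,
\]
where the coordinates $c^a$ on $\g[1]$ have degree one. The algebra $R_Y[c]$ consists of the functions on the $(-1)$-shifted cotangent bundle of $Y\times\g[1]$. Let $\eta_0$ be the Liouville form and $\{\,,\}$ the Poisson bracket. A function, form or vector field is \emph{basic} if it is $G$-invariant and its coefficients do not depend on $c$. It may involve $d_vc^a$ or $\partial_a:=\partial/\partial c^a$. For example, $\eta_0$ is basic.

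Let $Q\in R_Y[c]$ be the Hamiltonian of the Chevalley--Eilenberg vector field of $Y\times\g[1]$. For an invariant function $f$ we have $\{Q+f,-\}=\partial_f+d_{CE}$, where $\partial_f$ is a differential on $R_Y$. The derived critical locus of $f$ on $Y/G$ is $\Spec(R_Y,\partial_f)/G$.

\begin{prop}\label{prop:chart}
After enlarging $G$, there exist $Y\subset Y_0\times\A^r$ as above, an equivariant \'etale map from $Y_0$ to a representation $V_0$, and an element
\[
S=f+S_1+\cdots+S_r,\qquad f\in\OO(Y)^G,\quad S_k\in\Lambda^k\otimes(R_Y^{-k})^G,
\]
with the following properties.
\begin{enumerate}[(a)]
\item There is an isomorphism $\Crit(f)/G\cong\cM\times_MB$ over $\A^r$. It respects the d-critical structure of each fibre, and $f$ vanishes at its critical points.
\item The master equation $dS+\{Q,S\}+\frac12\{S,S\}=0$ holds.
\item Write $S_1=\sum dt_i\,\xi_i$. The vector fields $\partial_{t_i}+\xi_i$ are tangent to $\Crit(f)$ and to the fibres of $\Crit(f)\to\cM$.
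\end{enumerate}
\end{prop}

\begin{proof}
Call a non-positively graded equivariant cdga $A$ \emph{smooth} if, as a graded algebra, it is the symmetric algebra of a projective module over a smooth $\C[t]$-algebra. For such $A$, let $\mathrm{Ex}(A)$ be the total complex of
\[
\big(A\to\Omega^1_{A/\C[t]}\to\g^\vee\otimes A\big)^G .
\]
This is the Cartan model of the relative de Rham complex of $\Spec A/G$, modulo the second step of the Hodge filtration. A $0$-cocycle $(\varphi,\eta)$ defines the exact $(-1)$-shifted $2$-form $d_v\eta$.

A \emph{flat connection} on $A$ is an invariant derivation $D$ of $A\otimes\Lambda$, of degree one and square zero, which extends $d$ and reduces to the differential of $A$ modulo the $dt_i$. It makes $\mathrm{Ex}(A)\otimes\Lambda$ into a complex.

\setcounter{step}{0}
\begin{step}
Every smooth model $A$ of $\fZ_B:=\fZ\times_PB'$ has a flat connection and a $0$-cocycle in $\mathrm{Ex}(A)\otimes\Lambda$ which reduces to a primitive of the symplectic form. The connection induced on $H^0(A)$ is the one given by the \'etale map $Z_B\to Z\times\A^r$.
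\end{step}

Every $(-1)$-shifted closed $2$-form over $\C$ is exact, see \cite[Section 3]{KPS} and \cite[Remark 6.1.3]{Park}. Choose a primitive on $\fM$. Its function part is constant on the reduced stack, and we normalize this constant to be zero.

Represent $\OO_{\fZ}$ by a sheaf of equivariant cdgas on $P$ which is free on a graded sum of vector bundles. Let $A$ be the algebra of sections of its pull-back to $B'$. The fields $\partial_{t_i}$ act on $A$ and commute, so they define a flat connection. The primitive is a hypercohomology class on $P$, and sections pulled back from $P$ are horizontal. As $B'$ is affine, the pulled back class is represented by a cocycle in $\mathrm{Ex}(A)\otimes\Lambda$.

It remains to transfer these data along a quasi-isomorphism $A_1\to A_2$ of smooth models, in either direction. Suppose that $D_2$ is given. We construct $D_1$ and a map of dg-algebras $\Psi\colon A_1\otimes\Lambda\to A_2\otimes\Lambda$ by induction on the form degree. Smoothness allows us to extend $D_1$ and $\Psi$ by one degree as a derivation and a map of graded algebras. The leading terms of $D_1^2$ and $\Psi D_1-D_2\Psi$ then form a cocycle in the cone of
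\[
\mathrm{Der}_{\C[t]}(A_1,A_1)^G\to\mathrm{Der}_{\C[t]}(A_1,A_2)^G .
\]
The cone is acyclic, so these terms can be corrected. If $D_1$ is given, we use $\mathrm{Der}_{\C[t]}(A_2,A_2)^G$ as the source instead. In both cases $\Psi$ induces a quasi-isomorphism on $\mathrm{Ex}\otimes\Lambda$, which transfers the cocycle.

\begin{step}
We find $Y$ and $f$ such that $(R_Y,\partial_f)$ is a model of $\fZ_B$ with primitive $(f,\eta_0)$.
\end{step}

Write the polarization $E$ as the image of an idempotent in $\End W\otimes\OO$. Let $Y_1$ be the product of the variety of idempotents of this rank with a large representation. Then $Z_B$ has an equivariant closed immersion into $Y_1$, and $E$ extends to $Y_1$. Since $Y_1$ is smooth and $G$ is reductive, the immersion extends to $\fZ_B$. Let $Y_0$ be the total space of $E\oplus T^\vee_{Y_1}$ and put $Y=Y_0\times\A^r$. We embed $\fZ_B$ in $Y$ through the zero section.

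Both $E^\vee$ and $T_{Y_1}^\vee$ surject onto $\Omega_{Z_B/\A^r}$. By Schanuel's lemma there is an isomorphism
\[
T_Y|_{Z_B}\cong E\oplus(T_{Y_1}\oplus T_{Y_1}^\vee)
\]
under which $\T_{\fZ}$ maps to the first summand by the polarization. The polarization and the hyperbolic form on the second summand make $\T_{\fZ_B/Y}|_{Z_B}\to\T$ Lagrangian.

Choose a smooth model $A$ with $A^0=\OO(Y)$, and a cocycle $(\varphi,\eta)$ representing the primitive. By adding the coboundary of an element of $A^{-1}$, we arrange that
\[
\eta\in(A^{-1}\otimes\Omega^1_Y)\oplus(A^{-2}\otimes\g^\vee).
\]
Put $f=\varphi$. Then $\eta$ defines a map of algebras $R_Y\to A$ which sends $\eta_0$ to $\eta$. The cocycle condition says that this map commutes with the differentials.

The form $d_v\eta$ vanishes on $\T_{\fZ_B/Y}$, so it determines a null-homotopy of the restricted symplectic form. The classes of such null-homotopies form a torsor under $H^{-2}(\wedge^2\mathbb L_{\fZ_B/Y})^G$. This group is unchanged by restriction to $Z_B$, and it is a quotient of $(\Sym^2A^{-1})^G$. Let $b=\sum b_{ij}x_ix_j$ be an element of the latter. Add to $(\varphi,\eta)$ the coboundary of the invariant part of $\sum b_{ij}x_i\,d_vx_j$, and normalize $\eta$ as before. This changes the null-homotopy by $b$. We may therefore assume that it is the Lagrangian one.

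The map $\fZ_B/G\to\Spec(R_Y,\partial_f)/G$ is then an equivalence on tangent complexes relative to $Y/G$. It is thus an \'etale closed immersion. After inverting an invariant function on $Y$, it is an equivalence. This gives (a).

\begin{step}
We make the connection Hamiltonian.
\end{step}

Apply Step 1 to $R_Y$, and let $\mathsf D=D+d_{CE}$ act on $R_Y[c]\otimes\Lambda$. Then $\mathsf D^2=0$ and $[\partial_a,\mathsf D]=L_a$, where $L_a$ is the action of the $a$th basis vector of $\g$. The cocycle gives a basic $1$-form $\eta$, congruent to $\eta_0$ modulo the $dt_i$, such that $L_{\mathsf D}\eta$ is $d_v$ of a basic function. This property persists if we change $\eta$ by $d_v$ of a basic function.

Let $\eta_k$ be the term of lowest form degree in $\eta-\eta_0$. Let $v$ be the basic vector field with $\iota_vd_v\eta_0=\eta_k$. It is nilpotent, and
\[
e^{-L_v}\eta\equiv\eta_0-d_v(\iota_v\eta_0)
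\]
modulo terms of form degree $>k$. After finitely many conjugations by such automorphisms $e^v$, we may assume that $\eta=\eta_0$. The relations $[\partial_a,\mathsf D]=L_a$ still hold. The vector fields induced on $Z_B$ by the part of $\mathsf D$ of form degree one change only by combinations of the $L_a$, with coefficients $v(c^a)$. They are therefore still tangent to the fibres of $Z_B\to\cM$.

The vector field $\mathsf D'=\mathsf D-d-\{Q+f,-\}$ is basic and vertical, and $L_{\mathsf D'}\eta_0$ is $d_v$ of a basic function. By Cartan's formula, $\mathsf D'=\{S_1+\cdots+S_r,-\}$ with $S_k$ basic. This gives (c).

Since $\mathsf D^2=0$, the left hand side of (b) has zero Hamiltonian vector field. It has degree one, so it equals $\sum g_i(t)\,dt_i$ with $g_i=(\partial_{t_i}+\xi_i)f$. The function $f$ vanishes on the reduced scheme of $Z_B$, and by (c) so does $g_i$. As $Z_B$ dominates $\A^r$, we get $g_i=0$. This gives (b).

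\begin{step}
We make the chart \'etale over a representation.
\end{step}

First replace $Y_0$ by its frame bundle, with structure group $H$, and replace $G$ by $G\times H$. Setting the new generators $\mathfrak h[2]$ to zero and projecting vector fields gives a surjection from the new dg Lie algebra of basic functions to the old one. Its kernel is acyclic in each form degree, because the differential identifies $\mathfrak h[2]$ with the vertical tangent bundle. The solution $S$ therefore lifts, by induction on the form degree. Now $T_{Y_0}\cong W_0\otimes\OO$ for a representation $W_0$.

Next choose an equivariant closed immersion $Y_0\subset W_1$ into a representation. Multiply $Y_0$ by $N=W_1\oplus W_1^\vee$, and add the hyperbolic form $q$ to $f$. For $x\in\g$, the vector field of $x$ on $N$ equals $\{q,\varpi_x\}$ for a unique constant bivector $\varpi_x$. The substitution $x\mapsto x-\varpi_x$ on the generators $\g[2]$ is compatible with the differentials and the brackets. It thus transports $S$ to a solution on the product.

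Finally, choose equivariant projections $p_y\colon W_1\to T_yY_0\cong W_0$, algebraic in $y$. The map
\[
Y_0\times N\to W_1\oplus W_0\oplus W_1^\vee,\qquad (y,w,w')\mapsto(y+w-p_yw,\ p_yw,\ w'),
\]
is \'etale along $Y_0\times\{0\}$. It becomes \'etale everywhere after we invert an invariant function equal to one on $Y_0\times\{0\}$. These operations preserve (a) and (c).
\end{proof}

\subsection{Quantization}
We use the following form of the formality theorem.

\begin{thm}\emph{(\cite[Sections 6 and 7]{Kon}; \cite[Appendix]{CF} in the graded case)}\label{thm:kon}
Let $\mathsf V$ be a finite dimensional graded vector space. There is an $L_\infty$-morphism $(U_n)_{n\geq1}$ from polyvector fields on $\mathsf V$ to Hochschild cochains of $\OO(\mathsf V)$, with the following properties.
\begin{enumerate}[(i)]
\item Each $U_n$ is given by $GL(\mathsf V)$-invariant differential operators with constant coefficients. It sends polyvectors of arities $p_1,\dots,p_n$ to a cochain of arity $\sum p_i-2n+2$, which vanishes if one of its arguments is constant.
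\item $U_1$ is the Hochschild--Kostant--Rosenberg map.
\item For $n\geq2$, $U_n$ vanishes if one of its arguments is a linear vector field.
\end{enumerate}
\end{thm}

We take $\mathsf V=V_0\oplus\g[1]$. By (i), the $U_n$ act on $Y\times\g[1]$, and they commute with $d$ and $G$. Modulo two, $R_Y[c]$ is the algebra of polyvector fields on $Y\times\g[1]$, and $Q+S$ is a Maurer--Cartan element. Hence
\[
m:=d+(\text{product})+\sum_{n\geq1}\frac1{n!}U_n(Q+S,\dots,Q+S)
\]
is a curved, strictly unital, $\Z/2$-graded $A_\infty$-structure on $\OO_Y[c]\otimes\Lambda$.

This sum is finite. Give $c^a$ ghost degree $1$ and $\partial_a$ ghost degree $-1$. For each term of $Q+S$, the form degree plus the ghost degree equals the arity. So a term of $U_n$ with form degree $k$, ghost degree $g$ and arity $p$ satisfies
\begin{equation}\label{count}
k+g=p+2n-2 .
\end{equation}
Since $k\leq r$ and $g\leq\dim G$, both $n$ and $p$ are bounded.

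The vector field $[\partial_a,Q+S]=L_a$ is linear. Theorem \ref{thm:kon} therefore gives
\begin{equation}\label{cartan}
[\partial_a,m]=L_a .
\end{equation}
Consider the curved $A_\infty$-category whose objects are the $\Z/2$-graded representations $(W,\rho_W)$ of $G$, with morphisms $\Hom(W,W')\otimes\OO_Y[c]\otimes\Lambda$. Twist it by the elements $\alpha_W=\sum c^a\rho_W(e_a)$, that is, insert them in all possible places in the operations $m$. The derivative $\partial_a\alpha_W$ is constant, so only the product sees it. Hence \eqref{cartan} holds for the twisted operations, where $L_a$ now acts on $W$ and $W'$ as well. The twisted operations thus preserve basic morphisms. We obtain a curved $A_\infty$-category $\mathcal A$ with
\[
\mathcal A(W,W')=\big(\Hom(W,W')\otimes\OO_Y\big)^G\otimes\Lambda .
\]

Its operations can be computed at $c=0$. A term of $U_n$ with $j$ insertions of $\alpha$ and $p'$ other arguments contributes only if $g=-j$. By \eqref{count}, its form degree is then $p'+2j+2n-2$. The structure of $\mathcal A$ is therefore
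\begin{equation}\label{structure}
d+m^{(0)}+S_1+(\text{terms of form degree}\geq2),
\end{equation}
where $m^{(0)}$ is the usual composition together with the curvature $f$. All the terms are polydifferential operators, so they act on holomorphic sections.

For an open set $O\subset Y\git G$, a \emph{twisted object} over $O$ is a pair $(W,\psi)$. Here $\psi$ is an odd holomorphic section of $\mathcal A(W,W)$ over $O$ such that $\sum_pm_p(\psi,\dots,\psi)=0$, where $m_p$ is the part of \eqref{structure} of arity $p$. Twisted objects form an $A_\infty$-category over $\C$. Let $\widetilde{\cC}$ be the associated sheaf on $Y\git G$. Modulo the $dt_i$, a twisted object is a matrix factorization of $\pm f$. The sign is irrelevant, since we can multiply $\psi$ by $\sqrt{-1}$.

\subsection{Proof of Theorem \ref{thm:glue}}
By Proposition \ref{prop:chart}(a), $B$ is a closed subscheme of $Y\git G$. We claim that
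\[
\cC:=\sigma^{-1}\widetilde{\cC}
\]
is a gluing. Fix $x\in M$. After a translation, $\sigma(x)$ lies over $t=0$. Let $(Y',f')$ be the fibre of $(Y,f)$ at $t=0$.

For small $s\in\C^r$, consider the time one flow of the invariant vector field $\sum s_i(\partial_{t_i}+\xi_i)$. It exists on $Y\git G$ near $\sigma(x)$. It also exists on the full preimage in $Y$, because generators of each module of covariants satisfy a linear differential equation along it. These flows identify a saturated neighborhood in $Y$ with $\pi^{-1}(O)\times\mathbb D$, where $O\subset Y'\git G$ is open and $\mathbb D$ is a polydisc. By Proposition \ref{prop:chart}(c), the projection to $\pi^{-1}(O)$ is compatible with the maps from the critical loci to $\cM$.

We use these coordinates, and we let $\iota$ be contraction with the Euler vector field of $\mathbb D$. Then $\iota S_1=0$. The equation $df+S_1(f)=0$ now shows that $f=f'$ is independent of $t$. Write \eqref{structure} as $d+m^{(0)}+\mathsf n$, so that
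\begin{equation}\label{mc}
d\mathsf n+[m^{(0)},\mathsf n]+\tfrac12[\mathsf n,\mathsf n]=0 .
\end{equation}
Suppose that the lowest term of $\iota\mathsf n$ has form degree $k\geq1$. Radial integration gives a cochain $g$ of form degree $k$ such that $\iota g=0$ and $\iota dg$ is this lowest term. Conjugation by $e^g$ replaces $\iota\mathsf n$ by
\[
e^{\ad g}(\iota\mathsf n)-\frac{e^{\ad g}-1}{\ad g}(\iota dg),
\]
which starts in form degree $>k$. After finitely many steps we have $\iota\mathsf n=0$. Contracting \eqref{mc} then shows that the Euler field kills $\mathsf n$, so $\mathsf n=0$.

Each $e^g$ is an $A_\infty$-isomorphism, possibly with a constant term, and it is the identity modulo the $dt_i$. It induces an isomorphism of the categories of twisted objects. We may therefore assume that the structure is $d+m^{(0)}$.

A twisted object is now a family of matrix factorizations of $f'$ with a flat superconnection along $\mathbb D$. We trivialize its part of form degree one along rays by solving a linear differential equation. The preceding argument then shows that the object is isomorphic to a constant family. By the holomorphic Poincar\'e lemma, the constant families form a full subcategory equivalent to the matrix factorizations of $f'$. The same holds over smaller open subsets of $O$ and smaller polydiscs. Hence $\widetilde{\cC}|_{O\times\mathbb D}$ is the inverse image of $\MF(Y'/G,f')$.

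The fibre of $B$ at $t=0$ is \'etale over $M$, so $(Y',G,f')$ is a critical chart over a neighborhood $U$ of $x$. The composite of $\sigma|_U$ with the projection to $O$ is the inclusion of $U$. We conclude that $\cC|_U\simeq\MF(Y'/G,f')|_U$.

Finally, let $y$ be a point of $\cM$ above $x'\in U$. The flow is equivariant, and the maps $e^g$ are trivial modulo the $dt_i$. So $\Theta_y$ and $H_y(E)$ can be computed at a point of $Y$ above $(y,\sigma(x'))$, from $T_Y$ and from $E$ modulo the $dt_i$. They do not depend on the chart. \qed

\section{Window categories and Hall products}\label{sec:local}

This section is local. We describe the summands of the window categories by inequalities on weights.

\subsection{Weights}\label{sub:weights}
Let $G$ be a product of general linear groups. Let $R=R^s\oplus V$ be a representation with $R^s$ self-dual, and let $f$ be an invariant germ with a critical point at the origin. Fix a rational character $\delta$ and a rational Weyl-invariant inner product, which identifies weights with cocharacters. Put $\kappa(\lambda)=\frac14\|\lambda\|_{R^s-\g}$. The \emph{excess} of a representation $\Gamma$ along $\lambda$ is
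\[
e_\lambda(\Gamma)=(\text{largest $\lambda$-weight of }\Gamma)-\kappa(\lambda)-\langle\lambda,\delta\rangle,
\]
and $e_\lambda(0)=-\infty$. For a germ $E$ of $\MF(R/G,f)$ at the origin, we set $e_\lambda(E)=e_\lambda(H_0(E))$. The \emph{level} of $E$ is the least $c\geq0$ such that $e_\lambda(E)\leq c|\lambda|$ for all $\lambda$.

The same definitions apply at nearby closed orbits, using the cocharacters of their stabilizers. By the existence of minimal models, upper bounds on the excess are open conditions. When $V=0$, the subsheaf of objects of level zero is the \emph{quasi-BPS category} centered at $\delta$.

Let $\Delta=\frac12\sum[0,\alpha]$ be the Minkowski sum over the weights of $R^s$. Its support function is $h_\Delta(\lambda)=\frac14\|\lambda\|_{R^s}$. For a dominant weight $\chi$, let $\Gamma_G(\chi)$ be the irreducible representation, and put $\hat\chi=\chi+\rho-\delta$. If $\lambda$ is dominant, then
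\begin{equation}\label{excess}
e_\lambda(\Gamma_G(\chi))=\langle\lambda,\hat\chi\rangle-h_\Delta(\lambda).
\end{equation}
Write $\hat\chi=p+\nu(\chi)$, where $p$ is the point of $\Delta$ nearest to $\hat\chi$. The level of $E$ is the maximum of $|\nu(\chi)|$ over the constituents $\Gamma_G(\chi)$ of $H_0(E)$.

Let $\Delta_\nu$ be the face of $\Delta$ on which $\nu$ is maximal. We have $\nu(\chi)=\nu$ if and only if $\hat\chi\in\nu+\Delta_\nu$. Comparing $p\in\Delta_\nu$ with its reflection in a root $\alpha$ gives
\begin{equation}\label{chamber}
\langle\alpha,\nu\rangle>0\ \Longrightarrow\ \langle\alpha,\nu+p\rangle>0 .
\end{equation}
In particular, $\nu(\chi)$ is dominant.

For a rational cocharacter $\nu$, let $\cW_\nu\subset\MF(R^\nu/G^\nu,f)$ be the subsheaf of objects of level zero with respect to
\begin{equation}\label{deltanu}
\delta^\nu=\delta+\nu+\tfrac12\det(R^s-\g)^{\nu>0}.
\end{equation}
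If $\nu$ is dominant, this means at the origin that every constituent $\Gamma_{G^\nu}(\chi)$ has $\hat\chi\in\nu+\Delta_\nu$. By \eqref{chamber}, such a weight $\chi$ is dominant for $G$. The objects of $\cW_\nu$ have $\nu$-weight $w_\nu=\kappa(\nu)+\langle\nu,\delta\rangle+|\nu|^2$.

\subsection{Hall products}
Consider the diagram
\[
R^\nu/G^\nu\xleftarrow{\ q\ }R^{\nu\leq0}/G^{\nu\leq0}\xrightarrow{\ p\ }R/G,
\]
and let $\Ind_\nu=p_*q^*$ be the categorical Hall product. Let $\tau_\nu(F)$ be the part of weight $w_\nu$ of $F|_{R^\nu}$.

\begin{lemma}\label{lem:ind}
Let $\nu\neq0$, and let $F$ be a germ of level at most $c=|\nu|$. Then $\tau_\nu F\in\cW_\nu$, and $\tau_\nu F=0$ if and only if $e_\nu(F)<c^2$. Suppose moreover that $V^{\nu>0}=0$, and let $E$ be a germ of $\cW_\nu$.
\begin{enumerate}[(a)]
\item We have $\Hom(F,\Ind_\nu E)=\Hom(\tau_\nu F,E)$.
\item For each constituent $\Gamma_G(\chi)$ of $H_0(\Ind_\nu E)$, a Weyl conjugate of $\hat\chi$ lies in $\nu+\Delta$. Moreover, either $\nu(\chi)$ is conjugate to $\nu$, or $|\nu(\chi)|<c$.
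\item The counit $\tau_\nu\Ind_\nu E\to E$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\nu$ is dominant and that $E$ and $F$ are minimal. If $|\nu(\chi)|\leq c$, then \eqref{excess} gives $e_\nu(\Gamma_G(\chi))\leq\langle\nu,\nu(\chi)\rangle\leq c^2$. The excess equals $c^2$ exactly when $\nu(\chi)=\nu$. In that case the part of $\Gamma_G(\chi)$ of weight $w_\nu$ is $\Gamma_{G^\nu}(\chi)$. This proves the first assertion.

For (a), we have $\Hom(F,\Ind_\nu E)=\Hom(p^*F,q^*E)$. The $\nu$-weights of $H_0(F)^\vee\otimes H_0(E)$ are non-negative. The coordinates on $R^{\nu<0}$ and on the unipotent radical of $G^{\nu\leq0}$ have positive weight. Taking invariants leaves only $\Hom(\tau_\nu F,E)$.

Compute $p_*$ by a \v Cech complex. The functor $\Ind_\nu$ then acts on the two components of a factorization separately, so it suffices to prove (b) and (c) for a bundle $\Gamma_{G^\nu}(\chi)\otimes\OO$ with $\hat\chi\in\nu+\Delta_\nu$. We use the Koszul resolution and the Borel--Weil--Bott theorem as in \cite[Section 3.2]{HLS}. They build the image of this bundle from $\Gamma_G(\chi)\otimes\OO$ and from bundles $\Gamma_G(\chi')\otimes\OO$, where $\hat\chi'$ is conjugate to $\hat\chi-\sigma_J$. Here $\sigma_J$ is the sum of a non-empty collection of weights of $R^{\nu>0}=(R^s)^{\nu>0}$.

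Since $R^s$ is self-dual, $\Delta$ is the sum of the polytope of $(R^s)^\nu$ and of the segments $[-\alpha/2,\alpha/2]$ for the weights $\alpha$ of $(R^s)^{\nu>0}$. So $\hat\chi-\sigma_J-\nu$ lies in $\Delta$ but not in $\Delta_\nu$. The distance from $\hat\chi-\sigma_J$ to $\Delta$ is therefore less than $c$. This proves (b). Only the term $\Gamma_G(\chi)\otimes\OO$ contributes to $\tau_\nu$, and the counit identifies its top weight part with $\Gamma_{G^\nu}(\chi)\otimes\OO$. This proves (c).
\end{proof}

\subsection{DT/PT quivers}
We now take $G=\prod_jGL(V_j)$ and $V=\bigoplus_jV_j$, with $\dim V=d$. We use the standard inner product on $\mathbb R^d$, and we let
\begin{equation}\label{quiver}
R^s=\C^N\oplus\bigoplus_j\Big(V_j^{\oplus a_j}\oplus(V_j^\vee)^{\oplus a_j}\oplus\End(V_j)^{\oplus3}\Big).
\end{equation}
Let $R^+$ and $R^-$ be the semistable loci of $R=R^s\oplus V$ for $\det V$ and for its inverse. Let $h(\lambda)=\sum_k\max(0,-\lambda_k)$ be the support function of the cube $[-1,0]^d$. By \eqref{excess}, we have $\hat\chi\in\Delta+[-1,0]^d$ if and only if $e_\lambda(\Gamma_G(\chi))\leq h(\lambda)$ for all $\lambda$.

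\begin{thm}\emph{(\cite[Section 3]{PTa}, based on \cite{HLS}; see also \cite[Lemma 5.8]{PTb})}\label{thm:window}
Write $\delta=\sum\delta_j\det V_j$, and assume that $2l\delta_j\notin\Z$ for $1\leq l\leq d$. The bundles $\Gamma_G(\chi)\otimes\OO$ with $\hat\chi\in\Delta+[-1,0]^d$ generate a subcategory of $D^b(R/G)$ which restricts equivalently to $D^b(R^+/G)$. Those with $\hat\chi\in\Delta$ generate a subcategory which restricts equivalently to $D^b(R^-/G)$.
\end{thm}

These equivalences are linear over $R\git G$. As usual, they persist after flat base change and for matrix factorizations. So the germs with $e_\lambda\leq h(\lambda)$ for all $\lambda$ restrict equivalently to factorizations on $R^+/G$. The germs of level zero restrict equivalently to factorizations on $R^-/G$.

\begin{lemma}\label{lem:cube}
If $\hat\chi\in\Delta+[-1,0]^d$, then $\nu(\chi)\in[-1,0]^d$.
\end{lemma}

\begin{proof}
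Write $\hat\chi=p+\nu$ with $p\in\Delta_\nu$. If the largest coordinate of $\nu$ is positive, let $\lambda$ be the indicator vector of the set where it is attained. Otherwise, if the smallest coordinate is less than $-1$, let $-\lambda$ be the indicator vector of the set where it is attained. In both cases $\langle\lambda,\nu\rangle>h(\lambda)$.

The function $h_\Delta$ is a combination of the absolute values of the coordinates and of their differences. Hence $h_\Delta(\nu-s\lambda)=h_\Delta(\nu)-sh_\Delta(\lambda)$ for small $s>0$. Pairing $\nu-s\lambda$ with $p$ gives $\langle\lambda,p\rangle\geq h_\Delta(\lambda)$. So $\langle\lambda,\hat\chi\rangle>h_\Delta(\lambda)+h(\lambda)$, contrary to the assumption.
\end{proof}

\section{The categorical DT/PT correspondence for projective 3-folds}\label{sec:global}

In this section we prove Theorems \ref{thm:main} and \ref{thm:pbw}. Gluings exist by Theorem \ref{thm:glue}. Let $\cC$ be any gluing on $\mathfrak T_X(\beta,n)$, or on $\fM_X(\gamma)$ with $\gamma$ symmetric.

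\subsection{Weight conditions on a gluing}
A closed point $x$ of $\mathcal T_X(\beta,n)$ is a complex
\[
I_C\oplus\bigoplus_jV_j\otimes\OO_{p_j}[-1],
\]
where $C$ is a Cohen--Macaulay curve and the points $p_j$ are distinct. We have $G_x=\prod GL(V_j)$ and $R_x=R^s\oplus V$, with $R^s$ as in \eqref{quiver} and $a_j=\mathrm{ext}^1(I_C,\OO_{p_j})$. The fibre $\cV_x$ is the sum of $V$ and a trivial representation. The open substacks $I_X(\beta,n)$ and $P_X(\beta,n)$ are the semistable loci of $(\det\cV)^{\pm1}$ relative to $M$, so in a minimal chart they are cut out by $R_x^+$ and $R_x^-$. See \cite[Subsection 1.3]{PTa} for these facts.

For $\fM_X(\gamma)$, Serre duality and the symmetry of $\gamma$ show that $R_x$ is self-dual. In this case we put $V=0$.

In both cases, $\Theta_x-V$ is self-dual. For a rational cocharacter $\lambda$ of $G_x$, let $|\lambda|^2$ be the sum of the squares of its weights on $\cV_x$. We set
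\[
\kappa(\lambda)=\tfrac14\|\lambda\|_{\Theta_x-V}.
\]
We also need a rational character $\delta$ of each $G_x$. For sheaves we take $\delta=0$. For pairs, call a cocharacter $\lambda$ \emph{elementary} if its weights on $\cV_x$ are $1,0,\dots,0$. Then $\kappa(\lambda)\in\frac12\Z$. Let $\delta$ be the unique rational character such that
\begin{equation}\label{delta}
\langle\lambda,\delta\rangle\in\{\varepsilon,\varepsilon+\tfrac12\},\qquad\kappa(\lambda)+\langle\lambda,\delta\rangle\in\varepsilon+\Z
\end{equation}
for all elementary $\lambda$. Here $\varepsilon$ is rational and $0<\varepsilon<1/(2\operatorname{rk}\cV)$.

If $x'$ is near $x$, then $G_{x'}$ is conjugate to a subgroup of $G_x$. The classes $\Theta_{x'}$ and $\cV_{x'}$ are the restrictions of $\Theta_x$ and $\cV_x$. The norm, $\kappa$ and $\delta$ are therefore compatible with restriction. For a germ $E$ of $\cC$ at $x$, we define $e_\lambda(E)$ and the level of $E$ from $H_x(E)$ as in Subsection \ref{sub:weights}. By Definition \ref{def:gluing}, they do not depend on the chart. Upper bounds on them define subsheaves of $\cC$.

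Near $x$, the chart is the product of a minimal chart with an orthogonal representation $N$. If $\dim N$ is odd, we first add two squares by \eqref{knorrer}, and we assign one to $N$ and one to the minimal chart. We then remove $N$ by \eqref{knorrer}. This gives an equivalence
\begin{equation}\label{reduced}
\cC|_U\simeq\MF(R/G_x,f)|_U,
\end{equation}
where $(R,f)$ is the minimal chart, or the minimal chart plus one square. The term $\frac14\|\lambda\|_N$ in the weights of $\mathsf S_N$ cancels the contribution of $N$ to $\kappa$. So \eqref{reduced} identifies the excess on $\cC$ with the excess of Section \ref{sec:local} for the character $\delta_x=\delta-\varsigma$, at every point of $U$.

For pairs, let $\lambda$ be elementary for $GL(V_j)$. By \eqref{quiver}, we have $\kappa(\lambda)\equiv a_j/2+\frac14\|\lambda\|_N$ modulo $\Z$. The weights of $\mathsf S_N$ are integers, so $\kappa(\lambda)\equiv a_j/2-\langle\lambda,\varsigma\rangle$. It now follows from \eqref{delta} that
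\begin{equation}\label{deltax}
\delta_x\equiv\sum_j\Big(\varepsilon+\frac{a_j}2\Big)\det V_j\quad\text{modulo characters of }G_x .
\end{equation}
In particular, Theorem \ref{thm:window} applies to $\delta_x$.

\subsection{The summands}
A rational cocharacter $\nu$ of $G_x$ is a grading of the corresponding sheaf or pair. Its \emph{type} $A$ is the list of the weights and the numerical classes of the graded pieces. The graded objects of type $A$ form a product of moduli stacks. Let $M_A$ be its good moduli space, and let $q_A\colon M_A\to M$ be the direct sum map. This map is finite, and its fibre over $x$ is the set of conjugacy classes of cocharacters of $G_x$ of type $A$. We put $|A|=|\nu|$. We denote by $\cC_{\leq c}$ the subsheaf of objects of level at most $c$.

\begin{prop}\label{prop:summand}
Let $A$ be a type such that $c=|A|>0$ and $V^{\nu>0}=0$. Let $\mathcal N_A\subset\cC_{\leq c}$ be the subsheaf of objects with $e_\nu<c^2$ for all $\nu$ of type $A$. There is a semiorthogonal decomposition
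\[
\cC_{\leq c}=\langle q_{A*}\cB_A,\ \mathcal N_A\rangle,
\]
where $\cB_A$ is a sheaf of categories on $M_A$. Near the point of $M_A$ given by $\nu$, it is equivalent to the sheaf $\cW_\nu$ of the chart \eqref{reduced}, and it is embedded by $\Ind_\nu$.
\end{prop}

\begin{proof}
Let $\mathcal N_A^\perp\subset\cC_{\leq c}$ be the subsheaf of objects all of whose germs are right orthogonal to $\mathcal N_A$. Consider the chart \eqref{reduced}. For $U$ small, $q_A^{-1}(U)$ is a disjoint union of neighborhoods of the points $\nu\in q_A^{-1}(x)$. The sheaves $\cW_\nu$ form a sheaf $\cW$ on this union.

The functors $\tau_A=\bigoplus\tau_\nu$ and $\Ind_A=\bigoplus\Ind_\nu$ are defined by the stacks of graded and filtered points of type $A$ in $R/G_x$. They therefore commute with passing to a Luna slice at a point $x'\in U$. This slice is $R_{x'}$ plus an orthogonal representation, so Lemma \ref{lem:ind} applies to it. Thus, on every stalk over $U$, the functor $\tau_A\colon\cC_{\leq c}\to q_{A*}\cW$ has kernel $\mathcal N_A$ and has the fully faithful right adjoint $\Ind_A$. It follows that $\cC_{\leq c}=\langle\mathcal N_A^\perp,\mathcal N_A\rangle$, and that $\Ind_A$ identifies $q_{A*}\cW$ with $\mathcal N_A^\perp|_U$.

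Consider the subsheaf of $q_A^{-1}\mathcal N_A^\perp$ whose stalk at $\nu\in M_A$ consists of the germs with $e_\nu<c^2$. Let $\cB_A$ be the quotient by this subsheaf. This definition does not involve a chart. Over $U$, the subsheaf is the kernel of $q_A^{-1}q_{A*}\cW\to\cW$, and on stalks this functor is the projection onto a direct factor. Hence $\cB_A\simeq\cW$ over $U$, and the natural functor $\mathcal N_A^\perp\to q_{A*}\cB_A$ is an equivalence.
\end{proof}

For the zero type we put $\cB_0=\cC_{\leq0}$. Lemma \ref{lem:ind}(b) shows that
\begin{equation}\label{orth}
q_{A*}\cB_A\subset\mathcal N_{A'}\qquad\text{if }A\neq A'\text{ and }|A|\leq|A'| .
\end{equation}

We next describe the charts $(R^\nu,G_x^\nu,f)$. The critical locus of $f|_{R^\nu}$ is the fixed locus of $\Crit(f)$. So this triple is a critical chart for the stack of graded objects of type $A$, with the d-critical structure pulled back from $\cM$. The symplectic form is additive under direct sums, see \cite[Section 8]{KPS}, so this is the product d-critical structure. By Lemma \ref{lem:minimal}, the chart is the product of the minimal charts of the factors, plus at most one square.

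\subsection{Proofs of the main theorems}\label{sub:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal E\subset\cC$ be the subsheaf defined by the inequalities $e_\lambda\leq h(\lambda)$. By \eqref{deltax} and Theorem \ref{thm:window}, the quotient functors
\[
\mathcal E\to\mathcal{DT}_X(\beta,n),\qquad\cB_0=\cC_{\leq0}\to\mathcal{PT}_X(\beta,n)
\]
are equivalences on stalks, and hence equivalences. It remains to decompose $\mathcal E$.

\setcounter{step}{0}
\begin{step}
Call a type \emph{admissible} if its weights lie in $[-1,0]$. We show that the sheaves $q_{A*}\cB_A$ with $A$ admissible form a semiorthogonal decomposition of $\mathcal E$.
\end{step}

Proposition \ref{prop:summand} applies to the non-zero admissible types. The sheaves $q_{A*}\cB_A$ lie in $\mathcal E$ by Lemma \ref{lem:ind}(b). They are semiorthogonal by \eqref{orth}, in the order stated in (c).

Let $E$ be a germ of $\mathcal E$ of level $c>0$. Choose a constituent $\Gamma_G(\chi)$ of its minimal model with $|\nu(\chi)|=c$. The type $A$ of $\nu(\chi)$ is admissible by Lemma \ref{lem:cube}. Let $E'$ be the fibre of $E\to\Ind_A\tau_AE$. Then $E'$ lies in $\mathcal E$, has level at most $c$, and satisfies $\tau_AE'=0$. For the other types $A'$ of norm $c$, we have $\tau_{A'}E'=\tau_{A'}E$. After finitely many such steps the level drops. There are only finitely many irreducible representations of level at most $c$, so we eventually reach $\cB_0$. This proves generation.

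\begin{step}
We identify the summands.
\end{step}

Let $\nu$ be admissible, with non-zero weights $\nu_1<\cdots<\nu_k$ of multiplicities $d_1,\dots,d_k$. Then $M_A=\prod_i\Sym^{d_i}(X)\times T_X(\beta,n')$. Write $V_j=V_j'\oplus\bigoplus_iV_{ij}$ for the weight decomposition. By Lemma \ref{lem:minimal} and the discussion after \eqref{orth},
\begin{equation}\label{fixed}
(R^\nu,f)\cong\Big(\prod_{i,j}\End(V_{ij})^{\oplus3}\times R',\ \sum_{i,j}\Tr x_{ij}[y_{ij},z_{ij}]+f'\Big).
\end{equation}
Here $(R',\prod GL(V_j'),f')$ is a critical chart of $\mathfrak T_X(\beta,n')$, and $R'$ is again a representation space of DT/PT quivers.

By \eqref{quiver}, we have
\[
\tfrac12\det(R^s-\g)^{\nu>0}=\det\g^{\nu>0}-\sum_{i,j}\frac{a_j}2\det V_{ij}.
\]
The first term is a character of $G_x^\nu$. So \eqref{deltanu} and \eqref{deltax} give
\[
\delta^\nu\equiv\sum_{i,j}(\nu_i+\varepsilon)\det V_{ij}+\sum_j\Big(\varepsilon+\frac{a_j}2\Big)\det V_j'
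\]
modulo characters. We remove the character by tensoring with a line bundle. Put $v_i=d_i(\nu_i+\varepsilon)$. The scalars of $\bigoplus_jV_{ij}$ act on $\cW_\nu$ with weight $v_i$, so $\cW_\nu=0$ unless every $v_i$ is an integer. For integers $v_i$, the condition $-1\leq\nu_i<0$ becomes $-1<v_i/d_i\leq0$. This is the index set of the theorem, and $|A|^2=\sum d_i(v_i/d_i-\varepsilon)^2$.

The condition defining $\cW_\nu$ splits over the factors of \eqref{fixed}. On the factor $\End(V_{ij})^{\oplus3}$, it says that the highest weights $\chi$ satisfy
\[
\chi+\rho\in\frac32\sum_{\alpha}[0,\alpha]+\frac{v_i}{d_i}\det V_{ij},
\]
where $\alpha$ runs over the roots of $GL(V_{ij})$. For fixed $i$, these conditions define the quasi-BPS category $\mathbb S(d_i)_{v_i}$ near the cycle $\sum_j(\dim V_{ij})p_j$, exactly as in \cite[Subsections 3.2 and 4.1]{PTb}. On the factor $R'$, the condition defines the window which Theorem \ref{thm:window} identifies with matrix factorizations on $R'^-$. This is a critical chart of $P_X(\beta,n')$.

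Thus $\cW_\nu$ consists of the factorizations of the sum of the potentials in \eqref{fixed} whose weights lie in the product of these windows. This is the product $\boxtimes_i\mathbb S(d_i)_{v_i}\boxtimes\mathcal{PT}(\beta,n')$ in (b), and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Take global sections over the compact space $T_X(\beta,n)$, and then take Grothendieck groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pbw}]
Here $V=0$, so Proposition \ref{prop:summand} applies to every non-zero type. Semiorthogonality is \eqref{orth}. The induction on the level in Step 1 above applies to every germ of $\cC$, and it proves generation. The chart $(R^\nu,G_x^\nu,f)$ is a product of critical charts of the stacks $\fM_X(\gamma_i)$. By definition, $\cW_\nu$ is the product of their quasi-BPS categories, centered at the components of $\delta^\nu$.
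\end{proof}

\begin{remark}
No summand is lost on taking global sections. Let $E$ be a non-zero germ of a summand at $x$. Tensor it with the Koszul complex on generators of the maximal ideal of $x$ in $R\git G_x$. The result is a non-zero object of the same summand. It is supported over $x$, so it extends by zero to all of $M$.
\end{remark}

\end{document}
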